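\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\ze}{\mathbb{Z}}
\newcommand{\re}{\mathbb{R}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Supercritical Spatial SIR Epidemics:\\ Sharp Finite-Size Corrections to the Spreading Speed}
\author{Claude}
\date{Autonomous unpublished manuscript}
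\maketitle

\begin{abstract}
We study the supercritical SIR epidemic on $\ze^2\times\{1,\dots,N\}$, whose spreading speed $\upsilon$ in the limit $N\to\infty$ was found by Zheng and Zhu. We determine the speed at finite village size up to an error $O((\log N)^{-3})$. In every direction with $\upsilon<1$, it equals
$\upsilon\,\big(1-\chi\,(\log N+\frac92\log\log N+O(1))^{-2}\big)$
with an explicit constant $\chi$. In dimension $d\ge2$, for a general finite range infection distribution, the coefficient $9/2$ becomes $3(d+1)/2$. We also locate the boundary of the cone in which the speed is exactly one. It obeys an expansion of the same form with coefficient $3$, the value predicted by Brunet, Derrida, Mueller and Munier for one-dimensional fronts.
\end{abstract}

\section{Introduction}
\subsection{SIR Model}
In the SIR model (\cite{KM27}), an individual is first susceptible, may become infected, and then recovers. In discrete time, an infection lasts one step, is passed on to each susceptible contact with a given probability, and leaves permanent immunity. When contacts are local, a large outbreak advances as a front. This paper is about how the speed of that front depends on the local population size.

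\subsection{Spatial SIR Model}
We work with the village model of \cite{lalley09}. There are $N$ individuals $(\x,i)$, $i\in[N]=\{1,\dots,N\}$, at every site $\x\in\ze^2$. An infected individual at $\x$ infects each susceptible individual at a site $\y$ with $\|\x-\y\|_1\le1$ independently with probability $(1+\theta)/(5N)$, where $\theta>0$ is fixed. As in \cite{ZZ}, the epidemic starts at the origin, either from one infected individual (IC1) or from a fixed positive fraction of the village (IC2).

Zheng and Zhu \cite[Theorem 2]{ZZ} identified the spreading speed, measured in the $\ell_1$ norm, when first time and then $N$ tend to infinity. Let
\[
\Lambda(\zeta)=\log\Big(\frac{1+\theta}{5}\,(1+2\cosh\zeta_1+2\cosh\zeta_2)\Big),\qquad
\cB=\{\bv\in\re^2:\zeta\cdot\bv\le\Lambda(\zeta)\text{ for all }\zeta\}.
\]
Their speed $\upsilon(\theta,\phi)$ is the $\ell_1$ norm of the boundary point of $\cB$ in direction $\phi$. (They express it by counting lazy random walk paths; the two forms agree by Cram\'er's theorem.) If $\theta<1.5$, then $\upsilon<1$ in all directions. If $\theta\ge1.5$, then $\upsilon(\theta,\phi)=1$ exactly when
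\[
a(\phi):=\frac{\min(|\sin\phi|,|\cos\phi|)}{|\sin\phi|+|\cos\phi|}\ge\kappa ,
\]
where $\kappa\in(0,1/2]$ solves $\kappa^\kappa(1-\kappa)^{1-\kappa}=(1+\theta)/5$ for $\theta<4$, and $\kappa=0$ for $\theta\ge4$. No rate of convergence in $N$ is given in \cite{ZZ}.

\subsection{Main Results}
We address three questions about villages of finite size.
\begin{enumerate}
\item[Q1.] Does the epidemic have a spreading speed when $N$ is fixed?
\item[Q2.] How far is this speed from its limit?
\item[Q3.] In which directions is it exactly one?
\end{enumerate}

The answer to Q1 is a shape theorem.

\begin{thm}\label{thm:shape}
For all large $N$ there is a deterministic norm $\|\cdot\|_N$ with the following property. Under IC1 or IC2, almost surely on the event that the epidemic lasts forever, for every $\eps>0$ and all but finitely many $\x$, all infections at $\x$ take place between times $(1-\eps)\|\x\|_N$ and $(1+\eps)\|\x\|_N$.
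\end{thm}

This result is of a standard type (see \cite{AP96,GM04}, and \cite{GP25} for the underlying estimate on transitive graphs). We need it to define the object of study. Let $\cB_N$ be the unit ball of $\|\cdot\|_N$, and let $\upsilon_N(\theta,\phi)=\|\x\|_1/\|\x\|_N$ for $\x$ in direction $\phi$.

We turn to Q2. If $\upsilon(\theta,\phi)<1$, the boundary point of $\cB$ in direction $\phi$ equals $\nabla\Lambda(\zeta)$ for a unique $\zeta$, and this $\zeta$ satisfies $\zeta\cdot\nabla\Lambda(\zeta)=\Lambda(\zeta)$. Put
\begin{equation}\label{eq:chi}
\sigma^2=\zeta\cdot\nabla^2\Lambda(\zeta)\,\zeta,\qquad \chi=\frac{\pi^2\sigma^2}{2\Lambda(\zeta)}>0 .
\end{equation}

\begin{thm}\label{thm:speed}
For every $\theta>0$ and every $\phi$ with $\upsilon(\theta,\phi)<1$, as $N\to\infty$,
\[
\upsilon_N(\theta,\phi)=\upsilon(\theta,\phi)\left(1-\frac{\chi}{\big(\log N+\frac92\log\log N+O(1)\big)^2}\right).
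\]
Equivalently,
\[
\frac{\upsilon_N(\theta,\phi)}{\upsilon(\theta,\phi)}=1-\frac{\chi}{\log^2N}+\frac{9\chi\log\log N}{\log^3N}+O\Big(\frac1{\log^3N}\Big).
\]
\end{thm}

The next theorem answers Q3 and covers the remaining directions.

\begin{thm}\label{thm:cone}
\begin{enumerate}[(i)]
\item Let $\theta\in(1.5,4)$. For all large $N$ there is $\kappa_N$ such that $\upsilon_N(\theta,\phi)=1$ if and only if $a(\phi)\ge\kappa_N$, and
\[
\kappa_N=\kappa+\frac{\pi^2\kappa(1-\kappa)\log\frac{1-\kappa}{\kappa}}{2\big(\log N+3\log\log N+O(1)\big)^2}.
\]
\item Let $\theta\ge1.5$. If $a(\phi)>\kappa$, then $\upsilon_N(\theta,\phi)=1$ for all large $N$. If $a(\phi)=\kappa$, then $1-\upsilon_N(\theta,\phi)=o((\log N)^{-2})$.
\end{enumerate}
\end{thm}

Thus $(\upsilon-\upsilon_N)\log^2N$ has an explicit limit for every $\theta$ and every $\phi$. In particular $\upsilon_N\to\upsilon$, as in \cite{ZZ}. The first assertion of (ii) can also be read from \cite[Theorem 5]{ZZ}. Two things are not determined here: the $O(1)$ terms, and the exact order of $1-\upsilon_N$ in the at most eight directions with $a(\phi)=\kappa$.

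Let us compare with earlier work, which concerns one-dimensional fronts. Brunet and Derrida \cite{BD97} predicted a correction of order $(\log N)^{-2}$ to the speed. Brunet, Derrida, Mueller and Munier \cite{BDMM06} then predicted that $\log N$ should be replaced by $\log N+3\log\log N$. The first prediction was proved by B\'erard and Gou\'er\'e \cite{BG10} for branching random walks with selection, and by Mueller, Mytnik and Quastel \cite{MMQ11} for the noisy KPP equation. The error in \cite{MMQ11} is $O(\log\log N/\log^3N)$, which is the size of the second term. Maillard \cite{Maillard16} obtained the second term for branching Brownian motion with selection on time intervals of length of order $\log^3N$; as he points out, this does not determine the asymptotic speed. Theorem~\ref{thm:cone}(i) concerns the edge speed of a one-dimensional system, and confirms the prediction of \cite{BDMM06} for that system. We know of no earlier proof of the second term for an asymptotic speed, and of no earlier identification of its dependence on the dimension. The link between flat pieces of limit shapes and oriented percolation goes back to \cite{DL81,Marchand02}.

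Here is a heuristic explanation of the coefficients. The front is driven by individuals in a strip of some width $\ell$ ahead of the saturated region, and confinement to the strip lowers the speed by about $\chi\upsilon/\ell^2$. Individuals cross the whole strip at rate $Ne^{-\ell}$ per unit time and per unit area of the front. The front keeps its memory for a time $\ell^3$, during which lineages diffuse a distance $\ell^{3/2}$ in each of the $d-1$ lateral directions. The width adjusts so that there is one crossing in each such cell: $Ne^{-\ell}\ell^{3}\ell^{3(d-1)/2}\approx1$.

\subsection{Connection to percolation}
As in \cite{lalley09,ZZ}, join two individuals by an open edge, independently, with the probability that one would infect the other. The infection time of an individual is then its graph distance, written $\dist$, from the initially infected set. We call this graph the $N$-percolation and use it throughout. Individuals are called vertices.

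\subsection{Generalization to other dimensions and distributions}
Let $d\ge2$, and let $p$ be a probability measure on $\ze^d$ that satisfies the assumptions of \cite[Section 1.5]{ZZ}: it is finitely supported, symmetric, irreducible and aperiodic. Let the edge between $(\x,i)$ and $(\y,j)$ be open with probability $(1+\theta)p(\y-\x)/N$, and put $\Lambda(\zeta)=\log\big((1+\theta)\sum_\x p(\x)e^{\zeta\cdot\x}\big)$.

\begin{thm}\label{thm:general}
Theorem~\ref{thm:shape} holds in this setting. Moreover, if $\zeta\cdot\nabla\Lambda(\zeta)=\Lambda(\zeta)$ and $\m=\nabla\Lambda(\zeta)$, then, with $\chi$ as in \eqref{eq:chi},
\[
\frac1{\|\m\|_N}=1-\frac{\chi}{\big(\log N+\frac{3(d+1)}2\log\log N+O(1)\big)^2}.
\]
\end{thm}

These points $\m$ are the boundary points of $\cB$ that lie in the interior of the convex hull of the support of $p$. Theorem~\ref{thm:speed} is a special case, and we give all proofs for general $d$ and $p$.

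\subsection{Plan of the paper}
Section~\ref{sec:shape} proves Theorem~\ref{thm:shape}. Section~\ref{sec:rw} collects estimates for a random walk in a strip. Section~\ref{sec:upper} proves the upper bound in Theorem~\ref{thm:general}, using a finite-size criterion in the spirit of \cite{Hammersley57,DT16}. Section~\ref{sec:lower} proves the lower bound by a block construction. The use there of a strip with two absorbing walls, controlled by first and second moments, comes from Berestycki, Berestycki and Schweinsberg \cite{BBS13}; see also \cite{Maillard16}. Section~\ref{sec:cone} proves Theorem~\ref{thm:cone}.

\section{Existence of the Spreading Speed}\label{sec:shape}
In this section $N$ is large and fixed, and constants may depend on $N$. Write $\Delta_n=[-n,n]^d\cap\ze^d$.

\begin{lemma}\label{lem:unique}
With probability at least $1-Ce^{-c\sqrt n}$, the set $\Delta_n\times[N]$ meets an infinite cluster, and any two of its vertices that lie in infinite clusters are at distance at most $N|\Delta_{5n}|$.
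\end{lemma}

\begin{proof}
Fix $\theta'\in(0,\theta)$. Write the $N$-percolation as the union of an $N$-percolation $G'$ with parameter $\theta'$ and an independent graph $G''$, in which each possible edge is open with probability at least $c/N$. Let $r_0$ be the $\ell_1$ range of $p$.

We use the following case of \cite[Theorems 3.1, 3.6 and 9.10]{BJR07}. Suppose that a finite set $Q\subset\ze^d$ is connected by steps of $p$, and that $((1+\theta')p(\y-\x))_{\x,\y\in Q}$ has spectral radius above one. Then, with probability tending to one as $N\to\infty$, the graph $G'$ on $Q\times[N]$ has a component containing a positive fraction of each village, and all its other components have size $o(N)$. Take such a $Q$ that contains $\Delta_{2r_0}$, and a second such set $Q'\supset Q+\Delta_1$. Let $\cC_\x$ be the largest component of $G'$ on $(\x+Q')\times[N]$. Call $\x$ \emph{good} if $\cC_\x$ meets every village within distance $2r_0$ of $\x$, and meets $\cC_\y$ for each nearest neighbor $\y$ of $\x$. Both $\cC_\x$ and $\cC_\y$ contain the giant component on $(\x+Q)\times[N]$ with high probability. So $\x$ is good with probability tending to one, and the range of dependence does not depend on $N$.

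A \emph{bad cluster} is a component of the set of bad sites for $\ell_\infty$ adjacency. Its \emph{hull} is its union with the finite nearest-neighbor components of its complement. A site is \emph{free} if it lies in no hull. By a Peierls bound, the following event has probability at least $1-Ce^{-c\sqrt n}$: for all $n'\ge4n$, every bad cluster meeting $\Delta_{n'}$ has diameter at most $\sqrt{n'}$. On this event, hulls meeting $\Delta_{3n}$ have diameter at most $2\sqrt n$, and we have two consequences.

First, every nearest-neighbor path in $\Delta_{3n}$ of diameter above $2\sqrt n+2$ contains a free site, because the site at which it leaves a maximal hull is free. Second, any two free sites of $\Delta_{3n}$ are joined by a nearest-neighbor path of good sites in $\Delta_{4n}$. Indeed, the sites outside the hull of a bad cluster that are $\ell_\infty$-adjacent to the cluster are good, and they form a nearest-neighbor connected set (\cite[Lemma 2.23]{Kesten86}, \cite{Timar13}). So we can walk around each bad cluster met on the way. Consequently the union $\cC$ of the $\cC_\x$ over free $\x\in\Delta_{3n}$ is connected within $\Delta_{5n}\times[N]$ and meets $\Delta_n\times[N]$. The same argument for larger $n$ shows that $\cC$ lies in an infinite cluster.

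Condition on such a $G'$. Explore the cluster of a vertex $o\in\Delta_n\times[N]$ inside $\Delta_{2n}\times[N]$, one vertex at a time, and stop on finding an open edge into $\cC$. A vertex within distance $r_0$ of a free site has a possible edge into $\cC$ whose $G''$ state is unrevealed when the vertex is processed. If $o$ is in an infinite cluster and the exploration never stops, it processes at least $c\sqrt n$ such vertices, by the first consequence above. This has probability at most $(1-c/N)^{c\sqrt n}$. A union bound over $o$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
By Lemma~\ref{lem:unique} there is a unique infinite cluster. Let $\x^*$ be a vertex of it whose site is closest to $\x$ in $\ell_\infty$, with ties broken in a translation invariant way. Then $\dist(\x^*,\y^*)$ is a stationary ergodic semimetric on $\ze^d$, and by the lemma it has moments of all orders. For such a semimetric, \cite[Theorem 1.2]{Bjorklund10} gives a deterministic seminorm with $\dist(\0^*,\x^*)=\|\x\|_N+o(\|\x\|_1)$ almost surely. It is a norm because edges have bounded length. Apply the lemma to the box of radius $\|\x\|_1^{1/(2d)}$ around $\x$. By Borel--Cantelli, all vertices of the infinite cluster at $\x$ are within distance $o(\|\x\|_1)$ of $\x^*$. The epidemic lasts forever exactly when the initial set meets the infinite cluster, and the theorem follows.
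\end{proof}

We will use the following consequence. Almost surely, for each vertex $o$ of the infinite cluster,
\begin{equation}\label{eq:BN}
\cB_N=\{\text{limit points of }\x_n/n:\ \dist(o,\{\x_n\}\times[N])\le n\}.
\end{equation}
In particular $\cB_N$ increases with $\theta$. It is convex and has the symmetries of $p$.

\section{Random Walk in a Moving Strip}\label{sec:rw}
In Sections~\ref{sec:rw}--\ref{sec:lower}, let $\bar p=(1+\theta)p$ and let $\zeta$ be as in Theorem~\ref{thm:general}. We write $\Lambda=\Lambda(\zeta)$, $\m=\nabla\Lambda(\zeta)$ and $\Sigma=\nabla^2\Lambda(\zeta)$. The estimates use only three facts: $\bar p$ has finite support, the differences of the points of its support generate $\ze^d$, and $\zeta\cdot\m=\Lambda>0$. These follow from the assumptions on $p$. We allow $d=1$ and non-symmetric $\bar p$ in the estimates, for use in Section~\ref{sec:cone}. Put
\[
\nu=\frac{3(d+1)}2,\qquad L=\log N+\nu\log\log N,\qquad \lambda_\ell=\frac{\pi^2\sigma^2}{2\ell^2},\qquad q(\x)=\bar p(\x)e^{\zeta\cdot\x-\Lambda}.
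\]
The probability measure $q$ has mean $\m$ and covariance $\Sigma$. Fix a linear map $Y$ from $\re^d$ onto $\re^{d-1}$ with kernel $\re\m$; it gives the lateral coordinates. Since $\zeta\cdot\m>0$, the map $\x\mapsto(\zeta\cdot\x,Y(\x))$ is invertible. If $d=1$, all conditions on $Y$ are void. Let $r=\Lambda+1+\max\{|\zeta\cdot\x|:\bar p(\x)>0\}$, and let
\[
\rho(z)=1+\max(0,\min(z,\ell-z)).
\]
From now on constants do not depend on $N$ or $\ell$, and both are taken large.

\subsection{Sine functions}
\begin{lemma}\label{lem:sine}
Let $\xi$ satisfy $|\xi|\le r$, $E\xi=O(\ell^{-3/2})$ and $E\xi^2=\sigma^2+O(1/\ell)$. Let $(X_n)$ be the random walk with steps $\xi$, and $\tau=\min\{n\ge1:X_n\notin(0,\ell)\}$.
\begin{enumerate}[(i)]
\item For $w\in\{0,3r\}$ there are $b=O(\ell^{-3/2})$ and $\mu=\exp(-\lambda_\ell+O(\ell^{-3}))$ such that $h_w(z)=e^{bz}\sin\frac{\pi(z+w)}{\ell+2w}$ satisfies $Eh_w(z+\xi)=\mu h_w(z)$ for all $z$.
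\item There is a constant $A_0$ such that, for $z\in[-r,\ell+r]$ and $n\le8\ell^3$,
\[
E_z\,e^{(\lambda_\ell-A_0\ell^{-3})\tau}\le C\rho(z),\qquad e^{\lambda_\ell n}E_z[\rho(X_n);\tau>n]\le C\rho(z).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $a=\pi/(\ell+2w)$. We have $Ee^{b\xi}\sin(a\xi)=a\,(E\xi+bE\xi^2+O(a^2+b^2))$, so this expectation vanishes for some $b=O(\ell^{-3/2})$. Then $\mu=Ee^{(b+\mathrm ia)\xi}$ is real, and
$\mu=1+bE\xi+\frac12(b^2-a^2)E\xi^2+O(\ell^{-3})=1-\lambda_\ell+O(\ell^{-3})$. This gives (i). On $[-2r,\ell+2r]$ the function $h_{3r}$ is comparable to $\rho/\ell$. Part (ii) follows from the positive martingale $\mu^{-(n\wedge\tau)}h_{3r}(X_{n\wedge\tau})$ and Fatou's lemma.
\end{proof}

\subsection{Upper bounds on the killed kernel}
Let $|\Lambda-s|\le2\lambda_\ell$, $H\in\re$ and $\ell^3/2\le T\le8\ell^3$. The \emph{height} of a site $\x$ at time $t$ is $X(\x,t)=\zeta\cdot\x-st-H$. Let $(S_t)$ be the random walk with step distribution $q$. Its height $X_t=X(S_t,t)$ has steps $\xi$ with $E\xi=O(\ell^{-2})$, so Lemma~\ref{lem:sine} applies. Define
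\[
\cP_{t,t'}(\x,\y)=e^{\lambda_\ell(t'-t)}P\big(S_{t'}=\y,\ 0<X_u<\ell\text{ for }t\le u\le t'\mid S_t=\x\big).
\]
As $H$ is arbitrary, it is enough to estimate $\cP_n=\cP_{0,n}$. We write $X(\y)$ and $\rho(\y)=\rho(X(\y))$ when the time is clear. Put $n_0=\lfloor\ell^2\rfloor$.

\begin{lemma}\label{lem:kernel}
Let $1\le n\le T$ and $0<X(\x)<\ell$.
\begin{enumerate}[(a)]
\item $\sum_\y\cP_n(\x,\y)\rho(\y)\le C\rho(\x)$.
\item $\sum_\y\cP_n(\x,\y)\le C$. If $n\ge n_0$, the sum is at most $C\rho(\x)/\ell$.
\item For fixed $\beta>0$,
\[
\sum_{n=1}^T\Big(\frac Tn\Big)^{1/3}\sum_\y\cP_n(\x,\y)e^{-\beta X(\y)}\le C_\beta\,(1+\ell-X(\x)).
\]
The same holds with $X$ replaced by $\ell-X$ on both sides.
\item $\cP_n(\x,\y)\le C\rho(\x)\rho(\y)\,\ell^{-\nu}(T/n)^{\nu}$.
\end{enumerate}
\end{lemma}

Part (d) rests on an inequality of Nash type (\cite{Nash58}) that keeps the exact principal eigenvalue. We prove it after Lemma~\ref{lem:kernel}.

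\begin{lemma}\label{lem:nash}
There is $c_0>0$ such that, for all $w\ge\ell$ and all finitely supported $f$ on $\ze^d$ vanishing outside a slab $\{H<\zeta\cdot\x<H+\ell\}$,
\[
\|q*f\|_2^2\le\big(1-2\lambda_\ell+C\ell^{-3}-c_0w^{-2}\big)\|f\|_2^2+C\ell^{-1}w^{-(d+1)}\|f\|_1^2 .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
Part (a) is in Lemma~\ref{lem:sine}(ii).

(b) For $n\le n_0$ we have $e^{\lambda_\ell n}\le C$. The function $g(z)=(z+r)(\ell+r-z)$ satisfies $Eg(z+\xi)\le g(z)-\sigma^2/2$ on $(0,\ell)$. Hence $E_z\tau\le C\ell\rho(z)$ and $P_z(\tau>n_0)\le C\rho(z)/\ell$. For $n\ge n_0$, apply this to the last $n_0$ steps and use (a).

(c) We have $Ee^{-\beta\xi}\ge1+c_\beta$, and $e^{-\beta z}\le C_\beta(1+r+\ell-z)/\ell$ on $[-r,\ell+r]$. Also $|E_zX_{\tau\wedge n_0}-z|\le n_0|E\xi|\le C$. Therefore
\begin{equation}\label{eq:green}
c_\beta\sum_{n<n_0}E_z[e^{-\beta X_n};\tau>n]\le E_ze^{-\beta X_{\tau\wedge n_0}}\le C_\beta\frac{1+\ell-z}{\ell}.
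\end{equation}
Since $T^{1/3}\le2\ell$, this bounds the terms $n<n_0$. For $k\ge1$, by (b) at time $kn_0$ and \eqref{eq:green}, the terms $kn_0\le n<(k+1)n_0$ contribute at most $C_\beta(\ell/k)^{1/3}\rho(\x)/\ell$. The sum over $k\le C\ell$ is at most $C_\beta\rho(\x)$. The second statement follows by reflection.

(d) Put $u_n=\|\cP_n(\x,\cdot)\|_2^2$ and $\rho=\rho(\x)$. Let $n_1=\lceil C_1\ell^2\rceil$, where $C_1\ge\max(2,d/c_0)$. Use (b) at time $n_0$, and the local bound $\max_\y q^{*k}(\y)\le Ck^{-d/2}$ for the next $n_1-n_0$ steps. This gives $u_{n_1}\le C\rho^2\ell^{-d-2}$. For $n_1\le n<T$, Lemma~\ref{lem:nash} with $w^2=c_0n/d$ and (b) give
\[
u_{n+1}\le(1+C\ell^{-3})(1-d/n)\,u_n+C\rho^2\ell^{-3}n^{-(d+1)/2}.
\]
Multiply by $(n+1)^d$, use $(n+1)^d(1-d/n)\le n^d$, and sum. We get $u_n\le C\rho^2\ell^{-3}n^{-(d-1)/2}$ for $n_1\le n\le T$. The same proof applies to the time-reversed walk. By Cauchy--Schwarz at time $\lfloor n/2\rfloor$, for $n\ge2n_1$,
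\[
\cP_n(\x,\y)\le C\rho(\x)\rho(\y)\ell^{-3}n^{-(d-1)/2}\le C\rho(\x)\rho(\y)\ell^{-\nu}(T/n)^{(d-1)/2}.
\]
For $n<2n_1$ we have $T/n\ge c\ell$, and (d) follows from $\cP_n\le C$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:nash}]
We transfer the problem to $\re^d$. Let
\[
\mathcal E=\|f\|_2^2-\|q*f\|_2^2=(2\pi)^{-d}\int_{[-\pi,\pi]^d}(1-|\hat q(k)|^2)\,|\hat f(k)|^2\,dk .
\]
Because the differences of the support generate $\ze^d$, on this cube we have
\begin{equation}\label{eq:symbol}
1-|\hat q(k)|^2\ge\max\big(k\cdot\Sigma k-C|k|^4,\ c|k|^2\big).
\end{equation}
Let $\psi$ be the $n$-fold convolution of the indicator of $[-\frac12,\frac12]^d$, so that $\hat\psi(k)=\prod_i\big(\frac{\sin(k_i/2)}{k_i/2}\big)^n$. We claim that for a large fixed $n$ and all $k$ in the cube,
\begin{equation}\label{eq:spline}
\sum_{j\in2\pi\ze^d}|\hat\psi(k+j)|^2\,(k+j)\cdot\Sigma(k+j)\le1-|\hat q(k)|^2 .
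\end{equation}
The term $j=0$ is at most $e^{-n|k|^2/12}\,k\cdot\Sigma k$. If $j_i\ne0$, then $\big|\frac{\sin((k_i+j_i)/2)}{(k_i+j_i)/2}\big|\le\frac{\min(|k_i|,2)}{|k_i+j_i|}\le\frac2\pi$. So the other terms add up to at most $C(2/\pi)^{2n}|k|^4$. Take $D$ large and then $n$ large. When $n|k|^2\ge D$, the second bound in \eqref{eq:symbol} gives \eqref{eq:spline}. When $n|k|^2\le D$, we have $1-e^{-n|k|^2/12}\ge c_Dn|k|^2$, and the first bound gives it.

Put $g=\sum_\x f(\x)\psi(\cdot-\x)$. By Plancherel's theorem, \eqref{eq:spline}, \eqref{eq:symbol} and $|\hat\psi(k)|^2\ge1-C|k|^2$,
\[
\int\nabla g\cdot\Sigma\nabla g\le\mathcal E,\qquad\|g\|_2^2\ge\|f\|_2^2-C\mathcal E,\qquad\|g\|_1\le\|f\|_1 .
\]
After the linear change of variables that turns $\Sigma$ into the identity, $g$ is supported in a slab of Euclidean width $\ell'=(\ell+C)/\sigma$. Expand $g$ in a sine series across the slab, with index $j\ge1$, and a Fourier integral along it, with variable $k\in\re^{d-1}$. The eigenvalue $\pi^2j^2/\ell'^2+|k|^2$ is always at least $\pi^2/\ell'^2$. It is at least $\eta:=\pi^2/\ell'^2+c_0w^{-2}$ unless $j=1$ and $|k|\le1/w$. These exceptional modes contribute at most $C\ell^{-1}w^{-(d-1)}\|g\|_1^2$ to $\|g\|_2^2$. Hence
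\[
\mathcal E\ge\eta\,(\|f\|_2^2-C\mathcal E)-C\ell^{-1}w^{-(d+1)}\|f\|_1^2 .
\]
Since $\eta=O(\ell^{-2})$ and $\pi^2/\ell'^2=2\lambda_\ell+O(\ell^{-3})$, the lemma follows.
\end{proof}

\subsection{A lower bound}
Put $W=\sqrt T$ and fix a center $y\in\re^{d-1}$. A site $\x$ is \emph{admissible} at time $t\in[0,T]$ if
\[
0<X(\x,t)<\ell,\qquad|Y_1(\x)-y_1|<W,\qquad\text{and}\quad X(\x,t)\in[\ell/4,3\ell/4]\ \text{ when }t\ge T-\ell^{3/2}.
\]
Define a starting set and two targets by
\begin{align*}
\cS_0&=\{\x:X(\x,0)\in[\ell/4,3\ell/4],\ \|Y(\x)-y\|_\infty\le W/2\},\\
\cS_\pm&=\{\x:X(\x,T)\in[2\ell/5,3\ell/5],\ \|Y(\x)-y\mp W\e_1\|_\infty\le W/2\}.
\end{align*}

\begin{lemma}\label{lem:target}
There is $c_1>0$ such that, for $\x\in\cS_0$ and each sign,
\[
e^{\lambda_\ell T}P_\x(S_t\text{ is admissible for all }t\le T,\ S_T\in\cS_\pm)\ge c_1 .
\]
\end{lemma}

\begin{proof}
Let $h=h_0$ be as in Lemma~\ref{lem:sine}, and $h_+=h\mathbf 1_{(0,\ell)}$. Let $Q$ be the Markov chain whose transition probabilities are proportional to $q(\text{step})\,h_+(\text{new height})$. Since $h\le0$ on $[-r,0]\cup[\ell,\ell+r]$, the normalizing constant at height $z$ is at least $\mu h(z)$. It equals $\mu h(z)$ when $\rho(z)>r+1$. Also $h(X_0)\ge c$ and $h_+\le C\rho/\ell$. So each path of length $n\le T$ satisfies
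\begin{equation}\label{eq:Q}
Q(\text{path})\le Ce^{\lambda_\ell n}P(\text{path})\,\rho(X_n)/\ell .
\end{equation}
By Lemma~\ref{lem:kernel}(b) and (c), for $1\le n\le T$ and $\eps>0$,
\begin{equation}\label{eq:Qbounds}
E_Q\frac1{\rho(X_n)}\le\frac C\ell,\qquad Q(\rho(X_n)\le\eps\ell)\le C\eps,\qquad\sum_{n\le T}Q(\rho(X_n)\le r+1)\le C.
\end{equation}

Suppose $d\ge2$. Write $Y(\text{step})=\eta+(\xi-E\xi)\,u$, with $u\in\re^{d-1}$ chosen so that $\eta$ is uncorrelated with $\xi$ under $q$. Then $E\eta=0$ because $Y(\m)=0$, and $\eta$ has a nondegenerate covariance $\Sigma'$. As the height stays in $(0,\ell)$, we have $Y(S_n)-Y(S_0)=\sum_{i\le n}\eta_i+O(\ell)$. At a height $z$ with $\rho(z)>r+1$, expand $h(z+\xi)$, using $h(z)\ge c\rho(z)/\ell$, $h'=O(1/\ell)$ and $h''=O(1/\ell^2)$. Under $Q$, the next $\eta_i$ then has conditional mean $O(1/(\ell\rho(z)))$ and conditional covariance $\Sigma'+O(1/\rho(z))$. At the other heights both are bounded. By \eqref{eq:Qbounds}, the accumulated drift has expected size $O(\ell)=o(W)$, and the accumulated error in the covariance has expected size $O(\ell^2)=o(T)$. The functional central limit theorem for martingales with bounded increments (\cite[Theorem 7.1.4]{EK86}) shows that $(Y(S_{\lfloor tT\rfloor})-Y(S_0))/W$ converges under $Q$ to a Brownian motion with covariance $\Sigma'$.

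Let $n_2=T-n_0$. With $Q$-probability at least $2c$, we thus have $|Y_1(S_t)-y_1|\le0.9W$ for all $t\le n_2$ and $\|Y(S_{n_2})-y\mp0.7W\e_1\|_\infty\le0.1W$. By \eqref{eq:Qbounds}, for a small fixed $\eps$ we may add the condition $\rho(X_{n_2})>\eps\ell$ and keep probability $c$. This last statement also holds for $d=1$. By \eqref{eq:Q}, the resulting event has $P$-probability at least $c\,e^{-\lambda_\ell n_2}$, with a smaller $c$. Apply Donsker's theorem under $P$ to the last $n_0$ steps. With probability bounded below, the height stays in $(0,\ell)$, it stays in $[2\ell/5,3\ell/5]$ during the last $n_0/2$ steps, and $Y$ moves by less than $0.1W$.
\end{proof}

\section{Spreading Speed: the Upper Bound}\label{sec:upper}
Let $f(\x,t)$ be a linear function, and let $\cD\subset\ze^d\times\ze_{\ge0}$ be a set containing $(\0,0)$ on which $f$ is bounded above. An open self-avoiding path with sites $\x_0,\dots,\x_n$ is an \emph{exit path} if $(\x_t-\x_0,t)\in\cD$ for $t<n$, but not for $t=n$. For $\alpha>0$ put
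\[
\Phi=\sum_{n\ge1}\sum_{(\x,i)}e^{f(\x,n)/2-\alpha n}\,P\big(\text{there is an exit path of length $n$ from $(\0,1)$ to $(\x,i)$}\big).
\]

\begin{lemma}\label{lem:criterion}
If $\Phi<1$, then $f(\bv,1)\le2\alpha$ for all $\bv\in\cB_N$.
\end{lemma}

\begin{proof}
Take an open self-avoiding path of length $n$ from $(\0,1)$ to a site $\x$ with $f(\x,n)\ge(2\alpha+\eps)n$. Cut it into successive exit paths and a last piece whose increments stay in $\cD$. If the exit paths have increments $(\y_i,n_i)$, then $\sum_i(f(\y_i,n_i)/2-\alpha n_i)\ge(\eps n-\sup_\cD f)/2$. The pieces share no edge. By the BK inequality (\cite{BK85}), the probability that increasing events occur disjointly is at most the product of their probabilities. Summing over the number, the lengths and the endpoints of the pieces, we find that such a path exists with probability at most $e^{(\sup_\cD f-\eps n)/2}\sum_{k\ge0}\Phi^k$. Now apply Borel--Cantelli and Theorem~\ref{thm:shape} to get the bound on the boundary of $\cB_N$, hence on $\cB_N$.
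\end{proof}

\begin{prop}\label{prop:upper}
Let $\delta=L^{-3/2}$. There are constants $A,A',z_0$ such that $\Phi\le1/2$ for all large $N$, when
\[
s=\Lambda-\lambda_L+AL^{-3},\quad\alpha=A'L^{-3},\quad f(\x,t)=\zeta\cdot\x-st,\quad\cD=\{f(\x,t)+\delta\|Y(\x)\|_\infty<z_0\}.
\]
Consequently $1/\|\m\|_N\le1-\lambda_L/\Lambda+CL^{-3}$.
\end{prop}

\begin{proof}
For $e\in\{\pm\e_1,\dots,\pm\e_{d-1}\}$, define $\zeta_e$ by $\zeta_e\cdot\x=\zeta\cdot\x+\delta\,e\cdot Y(\x)$, and put $f_e(\x,t)=\zeta_e\cdot\x-st$. (If $d=1$, take the single vector $\zeta_e=\zeta$.) Then $\cD=\{\max_ef_e<z_0\}$. Let $q_e(\x)=\bar p(\x)e^{\zeta_e\cdot\x-\Lambda(\zeta_e)}$. Under $q_e$, the increments of $f_e$ and their negatives satisfy the hypotheses of Lemma~\ref{lem:sine} with $\ell=L$, with constants that do not depend on $A$ once $N$ is large. Since $Y(\m)=0$, we have $\Lambda(\zeta_e)=\Lambda+O(\delta^2)=\Lambda+O(L^{-3})$. So we can fix $A$ such that $\Lambda(\zeta_e)-s\le\lambda':=\lambda_L-A_0L^{-3}$. The expected number of open self-avoiding paths from a given vertex along given sites $\x_0,\dots,\x_k$ is then at most
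\begin{equation}\label{eq:first}
\prod_{t=1}^k\bar p(\x_t-\x_{t-1})\le e^{\lambda'k}\,e^{-f_e(\x_k-\x_0,k)}\prod_{t=1}^kq_e(\x_t-\x_{t-1}).
\end{equation}

For each possible endpoint $(\x,n)$ of an exit path, choose $e$ maximizing $f_e(\x,n)$. Then $z_0\le f_e(\x,n)<z_0+r$, while $f_e<z_0$ at all earlier times. We distinguish two kinds of exit paths.

For paths of the first kind, $f_e>z_0-L$ throughout. Since $f(\x,n)\le f_e(\x,n)$, \eqref{eq:first} and Lemma~\ref{lem:sine}(ii) bound their contribution to $\Phi$ by
\[
e^{-z_0/2}\sum_eE_{L-z_0}\,e^{\lambda'\tau}\le C(1+z_0)e^{-z_0/2}.
\]
Fix $z_0$ so that this is at most $1/4$.

For a path of the second kind, keep only the piece after the last time at which $f_e\le z_0-L$. Along this piece $f_e$ increases by at least $L$, and the piece has only $N$ possible starting vertices, given its sites. Read it backwards from $(\x,n)$. By \eqref{eq:first} and Lemma~\ref{lem:sine}(ii) for the reversed walk, started at a height $z\in[L,L+r)$,
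\[
\sum_{i\in[N]}P\big(\text{an exit path of the second kind ends at $(\x,i)$ at time $n$}\big)\le Ne^{-L}E_z\,e^{\lambda'\tau}\le CNe^{-L}.
\]
At the endpoint, $f(\x,n)\le z_0+r-\delta\|Y(\x)\|_\infty$. Comparing with an integral in the coordinates $(\zeta\cdot\x,Y(\x))$, we get for each $n$
\[
\sum_\x e^{-\delta\|Y(\x)\|_\infty/2}\,\mathbf 1\{z_0\le f(\x,n)+\delta\|Y(\x)\|_\infty<z_0+r\}\le C\delta^{-(d-1)}.
\]
So paths of the second kind contribute at most
\[
Ce^{z_0/2}\,Ne^{-L}\,\delta^{-(d-1)}\,\alpha^{-1}\le Ce^{z_0/2}\,L^{-\nu+3(d-1)/2+3}/A'=Ce^{z_0/2}/A',
\]
which is at most $1/4$ for large $A'$. Finally, apply Lemma~\ref{lem:criterion} to $\bv=\m/\|\m\|_N$ and use $\zeta\cdot\m=\Lambda$.
\end{proof}

\section{Spreading Speed: the Lower Bound}\label{sec:lower}
\subsection{A branching random walk inside the epidemic}
Consider a branching random walk on $\ze^d\times[N]$, started from particles at distinct vertices outside a forbidden set $F$. A particle at $(\x,i)$ gives birth at each vertex $(\y,j)$ independently with probability $\bar p(\y-\x)/N$, provided that the step is permitted by a given rule. The rule may depend on the sites visited by the line of descent, but not on the labels. The initial particles are \emph{clean}. A later particle is clean if its parent is clean, its vertex is not in $F$, and no other particle of the same or an earlier generation occupies its vertex.

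We couple this process with the $N$-percolation. For a permitted step from a clean particle of generation $t$ to a vertex that is outside $F$ and is not occupied in generations $0,\dots,t$, use the state of the corresponding edge. For all other steps use independent coins. No edge is used twice, so the law is correct. Each clean particle of generation $t$ is joined to the initial set by an open path of length $t$. Every examined edge is incident to a clean particle that has reproduced; we call the vertices of these particles \emph{processed}.

The expected number of lines of descent from a given particle along given sites $\x_0,\dots,\x_n$ is $\prod_t\bar p(\x_t-\x_{t-1})$, and all label sequences contribute equally. Given that a line is present, all other births keep their law. Its last particle can fail to be clean in two ways:
\begin{enumerate}[(U1)]
\item at some time $t\ge1$ the line visits $F$, an initial vertex, or one of its own earlier vertices;
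\item at some time $t\ge1$ it visits a vertex occupied at a time $t'\in[1,t]$ by a particle off the line.
\end{enumerate}
A particle off the line descends from an initial particle or branches off the line. The expected number of such particles at a given vertex is at most $1/N$ times the corresponding mean number at its site.

We record a crude estimate for Section~\ref{sec:cone}.

\begin{lemma}\label{lem:crude}
Let $F=\emptyset$ and start from $M$ particles. Suppose that each particle has on average at most $\Gamma_0\ge1$ descendants in each generation up to generation $n$. Then the number of particles of generation $n$ in a given set of sites has variance at most $nM\Gamma_0^3$. The expected number of particles of generation $n$ that are not clean is at most $Cn^3M^2\Gamma_0^2/N$.
\end{lemma}

\begin{proof}
Reveal the generations one by one. Births are independent Bernoulli variables, so the variance of a sum over generation $n$ is at most
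\begin{equation}\label{eq:var}
\sum_{t=1}^nE\sum_{\text{particles of generation }t}(\text{expected contribution of the particle})^2 .
\end{equation}
This gives the first bound. The expected number of lines is at most $M\Gamma_0$. Averaged over labels, (U1) or (U2) has probability at most $2n^2(M+n)\Gamma_0/N$ for each line.
\end{proof}

\subsection{The block estimate}
Let $L/2\le\ell\le L$. Use the notation of Section~\ref{sec:rw} with
\[
T=\lfloor L^3\rfloor,\qquad s=s_\ell:=\Lambda-\lambda_\ell-A\ell^{-3},
\]
where $A$ is now fixed so that $c_1e^{A/2}\ge3$, with $c_1$ from Lemma~\ref{lem:target}. For large $N$ we have $|\Lambda-s|\le2\lambda_\ell$ and $s\ge\Lambda/2$. The \emph{weight} of a vertex or particle at $(\x,t)$ is $\omega(\x,t)=\ell e^{X(\x,t)-\ell}$. A \emph{seed} is a set of vertices with sites in $\cS_0$ whose total weight at time $0$ lies in $[K,K+1]$. Each such vertex has weight at most one, so any set of them with weight at least $K$ contains a seed. Put $\beta=1/(3\nu)$.

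\begin{prop}\label{prop:block}
Let $1\le K\le e^{L-\ell}$, and let $F$ contain at most $N^{0.9}$ vertices at each site. Start the branching random walk from a seed disjoint from $F$, and permit births at admissible sites only. With probability at least
\[
1-C\big(K^{-1}+(Ke^{\ell-L})^\beta+N^{-0.01}\big),
\]
at most $N^{0.9}$ particles are born at times $t\in[T-\ell^{3/2},T]$, and for each sign the clean particles in $\cS_\pm$ at time $T$ have total weight at least $K$.
\end{prop}

\begin{proof}
For an admissible sequence of sites,
\begin{equation}\label{eq:tilt}
\prod_{u=t+1}^{t'}\bar p(\x_u-\x_{u-1})=e^{A(t'-t)/\ell^3}\,\frac{\omega(\x_t,t)}{\omega(\x_{t'},t')}\,e^{\lambda_\ell(t'-t)}\prod_{u=t+1}^{t'}q(\x_u-\x_{u-1}).
\end{equation}
So the mean number $\cM_{t,t'}(\x,\y)$ of descendants at $(\y,t')$ of a particle at $(\x,t)$ satisfies
\begin{equation}\label{eq:mean}
\cM_{t,t'}(\x,\y)\le Ce^{X(\x,t)-X(\y,t')}\,\cP_{t,t'}(\x,\y).
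\end{equation}

\emph{Step 1: the number of particles.} We have $Ke^{3\ell/4}\le e^{7L/8}$. Hence the seed has at most $e^{7L/8}\le N^{0.9}$ vertices. By \eqref{eq:mean} and Lemma~\ref{lem:kernel}(b), each generation $t\ge T-\ell^{3/2}$ has mean size at most $Ce^{7L/8}$. By Markov's inequality, these generations contain more than $N^{0.9}$ particles with probability at most $N^{-0.01}$.

\emph{Step 2: the total weight.} Let $Z_\pm$ be the weight of all particles in $\cS_\pm$ at time $T$. By \eqref{eq:tilt} and Lemma~\ref{lem:target}, $EZ_\pm\ge c_1e^{A/2}K\ge3K$. Admissible sites at time $T$ have $\rho\ge\ell/4$. So by Lemma~\ref{lem:kernel}(a), a particle at $(\y,t)$ contributes on average at most $C\omega(\y,t)\rho(\y)/\ell$. By \eqref{eq:var}, \eqref{eq:mean} and Lemma~\ref{lem:kernel}(c),
\[
\Var Z_\pm\le C\sum_{\text{seed}}\omega(\x,0)\,\frac1\ell\sum_{t=1}^T\sum_\y\cP_t(\x,\y)\,\rho(\y)^2e^{-(\ell-X(\y))}\le CK .
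\]
Hence $P(Z_\pm<2K)\le C/K$.

\emph{Step 3: the weight that is lost.} Let $U$ be the weight at time $T$ of the particles that are not clean. Consider a line with sites $\x_0,\dots,\x_T$ and heights $X_0,\dots,X_T$. The fraction of label sequences for which (U1) holds is at most $T(2N^{0.9}+T)/N\le N^{-0.05}$. The probability of (U2) is at most $\min(1,\Gamma)$, where
\[
\Gamma=\frac1N\sum_{1\le t'\le t\le T}\Big(\sum_{\text{seed}}\cM_{0,t'}(\x,\x_t)+\sum_{u=1}^{t'-1}\cM_{u,t'}(\x_u,\x_t)\Big).
\]
Note that $e^\ell/(N\ell^\nu)\le Ce^{\ell-L}$ and $X(\x_t,t')=X_t+s(t-t')$. By \eqref{eq:mean} and Lemma~\ref{lem:kernel}(d),
\[
\frac1N\cM_{u,t'}(\x_u,\x_t)\le Ce^{\ell-L}\;\rho(X_u)e^{-(\ell-X_u)}\;e^{-X_t/2-s(t-t')/2}\Big(\frac T{t'-u}\Big)^\nu .
\]
The same bound holds for a seed vertex with $u=0$, and there $\rho(\x) e^{-(\ell-X(\x))}\le\omega(\x,0)$. Since $(t-u)/(t'-u)\le1+t-t'$, summing over $t'$ replaces $t'$ by $t$ at the cost of a constant. Thus
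\[
\Gamma\le CKe^{\ell-L}\Big(\sum_te^{-X_t/2}\Big(\frac Tt\Big)^\nu+\sum_{1\le u<t}e^{-(\ell-X_u)/2}e^{-X_t/2}\Big(\frac T{t-u}\Big)^\nu\Big).
\]
The factor $(T/(t-u))^\nu$ is too singular to be integrated directly. We use $\min(1,\Gamma)\le\Gamma^\beta$ and the subadditivity of $x\mapsto x^\beta$ to get $\min(1,\Gamma)\le C(Ke^{\ell-L})^\beta(\Gamma_1+\Gamma_2)$, where
\[
\Gamma_1=\sum_te^{-\beta X_t/2}\Big(\frac Tt\Big)^{1/3},\qquad\Gamma_2=\sum_{1\le u<t}e^{-\beta(\ell-X_u)/2}e^{-\beta X_t/2}\Big(\frac T{t-u}\Big)^{1/3}.
\]

Integrate these sums against the measure $e^{\lambda_\ell T}P_\x$ restricted to admissible paths, which has mass at most $C$. By Lemma~\ref{lem:kernel}(a), the part of the path after time $t$ gives a factor at most $C\rho(X_t)/\ell$, and $\rho(z)e^{-\beta z/2}\le Ce^{-\beta z/4}$. By Lemma~\ref{lem:kernel}(c), the integral of $\Gamma_1$ is at most $C(1+\ell)/\ell\le C$. For $\Gamma_2$, the same argument started at time $u$ bounds the sum over $t$ by $C(1+\ell-X_u)/\ell$. So the integral of $\Gamma_2$ is at most
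\[
\frac C\ell\sum_{u=1}^T\sum_\y\cP_u(\x,\y)e^{-\beta(\ell-X(\y))/4}\le C,
\]
by the second statement of Lemma~\ref{lem:kernel}(c). With \eqref{eq:tilt} we conclude that
\[
EU\le CK\big((Ke^{\ell-L})^\beta+N^{-0.05}\big).
\]
Markov's inequality bounds $P(U>K)$. On $\{Z_\pm\ge2K,\ U\le K\}$, the clean weight in $\cS_\pm$ is at least $K$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}
Let $d\ge2$. Fix $\eps>0$ so small that oriented site percolation on $\{(j,k):k\ge0,\ j+k\text{ even}\}$ with parameter $1-\eps$ survives with positive probability (\cite{Du84}). Choose a large constant $K$, then a large constant $A_1$, and put $\ell=L-A_1$. For large $N$, the failure probability in Proposition~\ref{prop:block} is below $\eps$.

Use the heights $X(\x,t)=\zeta\cdot\x-st$. Block $(j,k)$ runs during $[kT,(k+1)T]$ and has lateral center $jW\e_1$. Block $(0,0)$ receives a deterministic seed, taken from one village of height $\ell/2+O(1)$ with $Y=O(1)$; this needs far fewer than $N$ vertices. A block that has a seed runs the coupled branching random walk. Its set $F$ consists of the vertices processed in earlier rows that lie at sites which are admissible for it at some time. The block stops and fails as soon as more than $N^{0.9}$ particles have been born at its last times, those within $\ell^{3/2}$ of its end. It \emph{succeeds} if the event of Proposition~\ref{prop:block} occurs. In that case it offers seeds, made of its clean particles of generation $T$, to blocks $(j\pm1,k+1)$. A block that is offered two seeds keeps one.

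Blocks of the same row use the disjoint regions $|Y_1-jW|<W$. A site used at a time $t<kT-\ell^{3/2}$ has $\zeta\cdot\x<\ell+st<skT$, so it is never admissible in row $k$. Hence, for a block in row $k$, the vertices of $F$ at any one site were all processed by a single block of row $k-1$ at its last times. There are at most $N^{0.9}$ of them. The vertices of a seed have not been processed, and all edges that the block may examine are still unrevealed. So, given the earlier rows, the blocks of row $k$ that have seeds succeed independently, each with probability at least $1-\eps$.

The set of blocks with seeds therefore dominates the cluster of the origin in the oriented site percolation. By symmetry of the latter, with positive probability this set contains infinitely many $(j,k)$ with $j\ge0$. The same is true with $j\le0$. A seed of block $(j,k)$ lies within distance $kT$ of the initial seed, at sites with $\zeta\cdot\x=skT+O(\ell)$ and $Y(\x)=jW\e_1+O(W)$. By \eqref{eq:BN}, $\cB_N$ contains points $\bv_\pm$ with $\zeta\cdot\bv_\pm=s$ and $Y(\bv_\pm)=\pm y_\pm\e_1$, where $y_\pm\ge0$. By convexity it contains the point with $\zeta\cdot\bv=s$ and $Y(\bv)=0$, which is $(s/\Lambda)\m$. Hence
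\[
1/\|\m\|_N\ge s/\Lambda\ge1-\lambda_L/\Lambda-CL^{-3}.
\]
With Proposition~\ref{prop:upper}, this gives $1/\|\m\|_N=1-\chi L^{-2}+O(L^{-3})$. Theorems~\ref{thm:general} and~\ref{thm:speed} follow.\qed

\section{The Speed One Cone}\label{sec:cone}
We return to the nearest-neighbor model on $\ze^2$. Call a path \emph{oriented} if all its steps are $\e_1$ or $\e_2$. Identify the site $(x,t-x)$ with the point $x\in\ze$ at time $t$. Oriented paths are then described by the one-dimensional kernel $\bar p(0)=\bar p(1)=(1+\theta)/5$. For $\theta\in(1.5,4)$, this kernel satisfies the assumptions of Section~\ref{sec:rw} with
\[
\zeta=\log\frac{1-\kappa}\kappa,\qquad\m=1-\kappa,\qquad\Lambda=\zeta(1-\kappa),\qquad\sigma^2=\zeta^2\kappa(1-\kappa).
\]
In this section we use that notation with $d=1$, so $L=\log N+3\log\log N$.

The set $\cB_N$ is convex, symmetric and contained in the $\ell_1$ unit ball. So the set of $u$ with $(u,1-u)\in\cB_N$ is empty or an interval $[\kappa_N,1-\kappa_N]$. In the latter case $\upsilon_N=1$ exactly when $a(\phi)\ge\kappa_N$. For Theorem~\ref{thm:cone}(i) we must show that the set is not empty and that
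\begin{equation}\label{eq:kappaN}
\zeta(1-\kappa_N)=\Lambda-\lambda_L+O(L^{-3}).
\end{equation}

\subsection{The upper bound in \eqref{eq:kappaN}}
Take $s,\alpha,z_0$ from Proposition~\ref{prop:upper} with $d=1$. For $D>0$, apply Lemma~\ref{lem:criterion} on $\ze^2$ with
\[
f(\x,t)=\zeta x_1-st-D(t-x_1-x_2),\qquad\cD=\{x_1+x_2=t,\ \zeta x_1-st<z_0\}.
\]
The oriented exit paths contribute at most $1/2$ to $\Phi$, by the proof of Proposition~\ref{prop:upper}. Every other exit path ends with its first non-oriented step, at a point where $f\le z_0+r-D$. These paths contribute at most $e^{(z_0+r-D)/2}\sum_nN(2n+1)^2e^{-\alpha n}$. For fixed $N$ this is below $1/2$ when $D$ is large. Hence $\zeta u\le s+2\alpha=\Lambda-\lambda_L+O(L^{-3})$ whenever $(u,1-u)\in\cB_N$.

\subsection{The lower bound in \eqref{eq:kappaN}}
There is now no lateral direction in which to go around a failed block. Instead we narrow the strip, which costs little and makes failure much less likely. Oriented edges used at different times are distinct, so Proposition~\ref{prop:block} applies with $F=\emptyset$.

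Say that a set of vertices, all at the same time, has \emph{level} $H$ if the sum of $e^{\zeta x-H}$ over those of its vertices with $\zeta x-H\in[L/3,2L/3]$ is at least $e^L/L$.

\begin{lemma}\label{lem:level}
Suppose that a set has level $H$ at time $0$. Let $1\le j\le L/20$ and $\ell=L-2j$. With probability at least $1-Ce^{-cj}$, the vertices reached from this set at time $T$ by open oriented paths in the strip $0<\zeta x-s_\ell t-H<\ell$ form a set of level $H+s_\ell T-j$.
\end{lemma}

\begin{proof}
We have $[L/3,2L/3]\subset[\ell/4,3\ell/4]$, and the vertices with heights in the first interval have weight at least $(\ell/L)e^{2j}\ge e^j$. So Proposition~\ref{prop:block} applies with $K=e^j$, and its failure probability is at most $C(e^{-j}+e^{-\beta j}+N^{-0.01})\le Ce^{-cj}$. On success, the vertices reached at heights $X\in[2\ell/5,3\ell/5]$ satisfy $\sum e^X\ge e^{j+\ell}/\ell\ge e^{L-j}/L$. For these vertices, $X+j\in[L/3,2L/3]$.
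\end{proof}

Put $M_0=\lceil N^{3/5}\rceil$ and $n=\lceil L\rceil$. Start from $M_0$ vertices at $x=0$; this set has level $-L/2$. Let $J$ be the smallest $j$ for which the event of Lemma~\ref{lem:level} occurs, with $J=\infty$ if there is none. If $J<\infty$, pass to the set reached for $j=J$. The level has then increased by $s_LT-O(J)$. Repeat this $n$ times. At each stage, given the past, $P(J=\infty)\le Ce^{-cL/20}$ and $E[e^{cJ/2};J<\infty]\le C$. So for a large constant $C_2$, with probability tending to one, the sum of the $n$ values of $J$ is at most $C_2n$. We give up if it exceeds this bound. The final set has level $s_LnT+O(L)$, so it contains at least $e^{L/3}/L$ vertices on $O(L)$ sites. Thus at time $nT$ we have reached at least $N^{1/4}$ vertices at one site $x=s_LnT/\zeta+O(L)$.

Next we steer to prescribed sites. Since $2(1+\theta)/5>1$, there is $k_0$ with $(\frac{1+\theta}5)^{2k_0+1}\binom{2k_0+1}{k_0}\ge4$. Let $N^{1/4}\le M\le M_0$. By Lemma~\ref{lem:crude}, from $M$ vertices at a site we reach in $2k_0+1$ steps at least $2M$ vertices at displacement $k_0$, except with probability $C/M+CM/N\le CN^{-1/4}$. The same holds for displacement $k_0+1$. Make $k=C_3n$ such moves, keeping at most $M_0$ vertices each time. This allows any total displacement in $[kk_0,kk_0+k]$. Take $C_3$ large, and put
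\[
\bar x=\lfloor s_LnT/\zeta\rfloor+kk_0+\lfloor k/2\rfloor,\qquad T'=nT+k(2k_0+1).
\]
We have shown that, with probability tending to one, $M_0$ vertices at $x=0$ reach $M_0$ vertices at each of the sites $\bar x$ and $\bar x+n$ at time $T'$. Only edges within distance $O(L)$ of the segment from $(0,0)$ to $(\bar x,T')$ are examined.

Use translates of this event as blocks at the space-time points $(i\bar x+jn,iT')$, $0\le j\le i$. Given the earlier rows, the blocks of a row have a range of dependence that is bounded in $N$. By \cite{LSS97}, Bernoulli variables with a fixed range of dependence and marginals close to one dominate independent Bernoulli variables with parameter close to one. So with positive probability the blocks percolate, and for every $i$ an open oriented path reaches a site $x\ge i\bar x$ at time $iT'$. By \eqref{eq:BN}, $(u,1-u)\in\cB_N$ for some
\[
u\ge\bar x/T'=s_L/\zeta-O(L/(nT))=(\Lambda-\lambda_L)/\zeta-O(L^{-3}).
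\]
This proves \eqref{eq:kappaN} and Theorem~\ref{thm:cone}(i).\qed

\subsection{Proof of Theorem~\ref{thm:cone}(ii)}
If $a(\phi)>\kappa$ and $\theta<4$, use (i). If $a(\phi)>\kappa$ and $\theta\ge4$, use (i) for a $\theta'<4$ with $\kappa(\theta')<a(\phi)$, and the monotonicity of $\cB_N$ in $\theta$. Now let $a(\phi)=\kappa$. There are three cases.

\emph{Case $1.5<\theta<4$.} Fix $\eps\in(0,1)$. For small $\Delta>0$, give the steps $\0,\e_1,\e_2$ the probabilities $\eps\Delta$, $(1-\eps\Delta)(1-\kappa+\Delta)$ and $(1-\eps\Delta)(\kappa-\Delta)$. Let $\bv$ be the mean step. The entropy of this distribution is at least
\[
\log\frac5{1+\theta}+\eps\Delta\log\frac1{\eps\Delta}-C\Delta ,
\]
which exceeds $\log\frac5{1+\theta}$ if we fix $\Delta$ small enough. By Jensen's inequality, $\bv\in\cB$. The same is true after slightly decreasing the probability of the step $\0$, so $\|\bv\|_1$ is strictly less than $\upsilon$ in the direction of $\bv$. By Theorem~\ref{thm:speed}, $\bv\in\cB_N$ for large $N$. The segment from $\bv$ to $(1-\kappa_N,\kappa_N)$ crosses the ray through $(1-\kappa,\kappa)$ at a point of $\ell_1$ norm at least $1-2\eps(\kappa_N-\kappa)$. So $1-\upsilon_N\le C\eps L^{-2}$ for large $N$, and $\eps$ is arbitrary.

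In the other two cases put $n=\lfloor L^3\rfloor$ and $M=\lceil\sqrt N\rceil$. We use paths made of $n$ ordinary steps and one special step, which is not the first step.

\emph{Case $\theta\ge4$, direction $\e_1$.} By monotonicity we may take $\theta=4$. Ordinary steps are $\e_1$ and special steps are $\pm\e_2$. Start from $M$ vertices at $(kn,j)$, with targets $(kn+n,j\pm1)$. The mean number of particles in each target is $nM$.

\emph{Case $\theta=1.5$, direction $\e_1+\e_2$.} Ordinary steps are $\e_1$ and $\e_2$, and the special step stays in the village. Start from $M$ vertices on the line $x_1+x_2=kn$ with $|x_1-x_2-j\sqrt n|\le\sqrt n/2$, and stay in the region $|x_1-x_2-j\sqrt n|<\sqrt n$. The targets are the corresponding windows with indices $j\pm1$ on the line $x_1+x_2=kn+n$. By Donsker's theorem, the mean number of particles in each target is at least $cnM$.

In both cases Lemma~\ref{lem:crude} applies with $\Gamma_0=Cn$. So with probability tending to one, each target contains $M$ clean particles after $n+1$ steps. Different rows $k$ use disjoint sets of edges, and within a row the range of dependence is bounded. By \cite{LSS97} the blocks percolate with positive probability. By \eqref{eq:BN}, $\cB_N$ contains a point with $v_1=n/(n+1)$ in the first case, and a point with $v_1+v_2=n/(n+1)$ in the second. By symmetry and convexity, $1-\upsilon_N\le1/(n+1)=O(L^{-3})$.\qed

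\end{document}
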